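# Hilbert's theorem with a sharp constant: the curvature of a large hyperbolic disc immersed in three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hyperbolic plane has no $C^2$ isometric immersion in $\mathbb R^3$, but every disc of finite radius $R$ has one. We determine how large its principal curvatures must be: the least possible value of their supremum is $(1+o(1))\cosh R$ as $R\to\infty$. This proves, with the exact exponent and constant, the exponential law observed numerically by Gemmer and Venkataramani, and shows that Minding's bobbin is asymptotically optimal. We also show that the least bending energy is $e^{2R}$ up to powers of $R$, and that asymptotically optimal surfaces approach the pseudosphere at two opposite ends.

The angle between the asymptotic lines satisfies the same equation as the Bloch angle of a two-level laser amplifier. A small seed grows like a Bessel function and then forms a pulse of universal shape. On a surface, the peak of this pulse is a singular edge.

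*Keywords:* Hilbert's theorem, isometric immersions, sine-Gordon equation, Maxwell–Bloch equations, non-Euclidean plates

*Mathematics Subject Classification:* 53A05, 53C42, 35L71, 35B40, 74K20

## 1. Introduction and results

In asymptotic coordinates $(u,v)$, a surface of Gauss curvature $-1$ in $\mathbb R^3$ has the metric
$$du^2+2\cos\phi\,du\,dv+dv^2, \tag{1.1}$$
where the angle $\phi$ between the asymptotic lines satisfies
$$\phi_{uv}=\sin\phi,\qquad 0<\phi<\pi. \tag{1.2}$$
The principal curvatures $k_1,k_2$ have absolute values $\tan(\phi/2)$ and $\cot(\phi/2)$, so the surface becomes singular when $\phi$ reaches $0$ or $\pi$.

Hilbert [8] proved that no such surface is complete, and Efimov [4] extended this to $C^2$ surfaces of curvature at most $-1$. On the other hand, the open disc $B_R$ of radius $R$ in the hyperbolic plane can be immersed for every $R$. Put $\kappa=\max(|k_1|,|k_2|)$ and
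$$\mathcal K(R)=\inf\,\sup_{B_R}\kappa,\qquad \mathcal W(R)=\inf\int_{B_R}(k_1^2+k_2^2)\,dA,$$
with both infima taken over $C^2$ isometric immersions $B_R\to\mathbb R^3$. Finding the growth of these quantities is the quantitative form of Hilbert's theorem. It also arises in elasticity, where the second integral is the limiting energy of a thin hyperbolic sheet [10].

The classical argument, based on the area formula of Hazzidakis [7], gives only $\mathcal K(R)\ge R^2/(2\pi)$. Gemmer and Venkataramani [5] found numerically that the growth is exponential, and identified surfaces of revolution of hyperboloid type, known as Minding's bobbins, as the optimal ones. Shearman and Venkataramani [12] put forward the law $\ln\mathcal K(R)\sim R$ on heuristic grounds, and used Bessel functions to estimate the angle in special sectors. Dajczer, Onti and Vlachos [1] proved exponential growth of the second fundamental form for complete hyperbolic manifolds immersed with flat normal bundle, but their theorem does not concern finite discs. We know of no earlier proof of an exponential lower bound for $\mathcal K$ or $\mathcal W$.

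The problem has an analogue in the work of Kotlyarov and Minakov [9], which follows Manakov [11], on the long laser amplifier. For real fields its equations are
$$\mathcal E_\tau+\mathcal E_\xi=\mathcal P,\qquad \mathcal P_\tau=\mathcal N\mathcal E,\qquad \mathcal N_\tau=-\mathcal E\mathcal P.$$
The substitution $u=\tau-\xi$, $v=\xi$, $\mathcal E=\phi_u$, $\mathcal P=\sin\phi$, $\mathcal N=\cos\phi$ reduces them to $\phi_{uv}=\sin\phi$. Theorem 1.1 of [9] describes two stages near the light cone.

- A small seed first grows like a modified Bessel function of $2\sqrt{uv}$. Only the product $uv$ matters, so even a thin layer along a long characteristic amplifies strongly.
- A pulse $\mathcal N\approx1-2\cosh^{-2}(\cdot)$ then forms. Its shape is universal, and its position depends logarithmically on the seed.

At the peak of the pulse $\phi=\pi$. A regular surface is therefore an amplifier that is not allowed to fire, and its seed must be small. This forces large curvature.

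Our proof has two similar stages, but cannot use the Riemann–Hilbert analysis of [9]. An arbitrary immersion has no causal initial data and no bounds on the derivatives of $\phi$. Moreover, $\phi$ may switch between values near $0$ and values near $\pi$. We replace the spectral analysis by an inequality for the four corners of an asymptotic rectangle (Lemma 3.1), which is insensitive to such switching.

### Formulation of results

The first theorem says that the curvature is large near the centre of the disc.

**Theorem 1.1** [Bending energy]. *There are absolute constants $c,C>0$ such that, for $R\ge8$, every $C^2$ isometric immersion of $B_R$ satisfies*
$$\int_{B_3}\kappa\,dA\ \ge\ c\,R^{-1/2}e^{R},$$
*where $B_3$ is concentric with $B_R$. Moreover,*
$$c\,R^{-1}e^{2R}\le\mathcal W(R)\le C\,R\,e^{2R}.$$

The second is our main result.

**Theorem 1.2** [Sharp constant]. *We have $\mathcal K(R)\le\cosh R$ for all $R$, and*
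$$\lim_{R\to\infty}\frac{\mathcal K(R)}{\cosh R}=1.$$

For the third, put $x=u+v$ and $y=u-v$, with the origin at the centre of the disc. Write $\phi[x,y]$ for the angle in these coordinates, continued first along $x=0$ and then along the lines $y=\mathrm{const}$.

**Theorem 1.3** [Near the rim]. *Let $R_n\to\infty$, and consider $C^2$ isometric immersions of $B_{R_n}$ with $\sup\kappa/\cosh R_n\to1$. Then the asymptotic lines can be oriented so that, for both signs,*
$$\phi_n[\pm(R_n+t),y]\ \longrightarrow\ 4\arctan(e^t/2)\qquad\text{in } L^1_{\rm loc}(\{t<\ln2\}).$$
*On each compact subset of this half-plane, the left side is defined for large $n$.*

**Remark 1.1.** The limit in Theorem 1.3 is the angle function of the pseudosphere, with its cuspidal rim at $t=\ln2$. It is also the rising half of the pulse of [9], since its cosine is $1-2\cosh^{-2}(t-\ln2)$.

**Remark 1.2.** The optimality of the bobbin is proved only asymptotically. We do not prove that $\mathcal K(R)=\cosh R$ for fixed $R$, and we obtain no rate in Theorem 1.2. The exact power of $R$ in $\mathcal W(R)$ also remains open.

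**Remark 1.3.** The proofs use an asymptotic net without branch points. They do not apply to the branched $C^{1,1}$ surfaces studied in [12, 2], for which [12] presents evidence of slower growth.

Section 2 sets up the coordinates and gives the upper bounds. Theorem 1.1 is proved in Section 3, and Theorems 1.2 and 1.3 in Section 4. The appendix contains a Liouville-type lemma.

**Notations.** The centre of $B_R$ is $O$, and $d$ is the hyperbolic distance. The letters $c,C$ denote positive absolute constants. Round brackets enclose the arguments $(u,v)$ and square brackets the arguments $[x,y]$. We use the norm
$$\|(u,v)\|=|u|+|v|=\max(|x|,|y|)$$
and call its open balls *diamonds*. The Bessel function $I_0(2\sqrt z)=\sum_{j\ge0}z^j/(j!)^2$ satisfies $I_0(s)\le e^s$ for $s\ge0$, and $I_0(s)\sim e^s/\sqrt{2\pi s}$ as $s\to\infty$.

## 2. Asymptotic coordinates and basic solutions

### Chebyshev nets

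We use the following result. It is classical for smooth immersions, and for $C^2$ immersions it is due to Hartman and Wintner [6]; see also [3].

**Proposition 2.1.** *A $C^2$ isometric immersion of a domain of the hyperbolic plane has $k_1k_2=-1$. Near each point there are $C^1$ coordinates $(u,v)$ for which $\partial_u,\partial_v$ are unit asymptotic vectors. Their angle $\phi\in(0,\pi)$ is continuous, and every coordinate rectangle $\Pi=[u_1,u_2]\times[v_1,v_2]$ satisfies*
$$\mu(\Pi):=\iint_\Pi\sin\phi\,du\,dv=\phi(u_2,v_2)+\phi(u_1,v_1)-\phi(u_1,v_2)-\phi(u_2,v_1). \tag{2.1}$$

We call a continuous function on a plane set a *regular solution* if it takes values in $(0,\pi)$ and satisfies (2.1) on all rectangles in that set. By (2.1), each such rectangle has $\mu(\Pi)<2\pi$.

With $\psi=\min(\phi,\pi-\phi)$ we have
$$\kappa=\cot(\psi/2)\ge 1/\sin\phi. \tag{2.2}$$
In the coordinates $x,y$, the metric (1.1) is
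$$\cos^2(\phi/2)\,dx^2+\sin^2(\phi/2)\,dy^2. \tag{2.3}$$

### Continuation of the coordinates

Since $B_R$ is simply connected, the two unit asymptotic fields can be chosen globally. The local coordinates then combine into a local $C^1$ diffeomorphism
$$w=(u,v):B_R\to\mathbb R^2,\qquad w(O)=0.$$
It need not be injective. Reversing the second field replaces $v$ by $-v$ and $\phi$ by $\pi-\phi$.

A *lift* over $\Omega\subset\mathbb R^2$ is a continuous map $X:\Omega\to B_R$ with $w\circ X=\mathrm{id}$. Two lifts over a connected set coincide if they agree at one point. For a lift over an open set, $\phi\circ X$ is a regular solution, which we again denote by $\phi$.

**Lemma 2.1.** *A lift $X$ over a convex set $\Omega$ extends to the union of the diamonds with centres $p\in\Omega$ and radii $R-d(O,X(p))$.*

*Proof.* By (1.1), the lift of a segment has length at most the norm of the segment. Every segment that starts at $p$ and lies in the corresponding diamond therefore lifts inside a compact subset of $B_R$. By the monodromy argument, these lifts form a lift over the diamond.

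If two of the diamonds meet, their intersection is convex and contains a point of the segment joining their centres. At that point both lifts agree with $X$, so they agree on the intersection. ∎

### Minding's bobbin

In Fermi coordinates along a geodesic through $O$, the hyperbolic metric is $ds^2+\cosh^2s\,dz^2$, and $B_R\subset\{|s|<R,\ |z|<R\}$. For $a=1/\cosh R$, the map
$$(s,z)\mapsto\Big(a\cosh s\cos\frac za,\ \ a\cosh s\sin\frac za,\ \ \int_0^s\sqrt{1-a^2\sinh^2\sigma}\,d\sigma\Big)$$
is an isometric immersion of the band $|s|<R$ (cf. [5, 12]). Its principal curvatures are $k$ and $-1/k$, where
$$k(s)=\frac{\sqrt{\cosh^2R-\sinh^2s}}{\cosh s}.$$
As $|s|$ increases from $0$ to $R$, the function $k$ decreases from $\cosh R$ to $1/\cosh R$. Hence $\mathcal K(R)\le\cosh R$.

For the energy, let $R\ge8$ and restrict the bobbin with parameter $R+1$ to $B_R$. There $1\le k\le\cosh(R+1)/\cosh s$. Since $dA=\cosh s\,ds\,dz$, we obtain
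$$\mathcal W(R)\le4\pi R\cosh^2(R+1). \tag{2.4}$$

## 3. Amplification of area. Proof of Theorem 1.1

### 3.1. The four-corner inequality

For a regular solution put
$$A(a,b)=\mu\big([-a,a]\times[-b,b]\big).$$
This function is $C^1$, is nondecreasing in each variable, and has a continuous mixed derivative.

**Lemma 3.1.** *We have*
$$|\sin A|\le A_{ab}\le4. \tag{3.1}$$
*If $A(a,b)\le1$, $0\le a_0\le a$ and $0\le b_0\le b$, then*
$$A(a,b)\ge\tfrac12\,A(a_0,b_0)\,I_0\Big(2\sqrt{(a-a_0)(b-b_0)}\Big). \tag{3.2}$$

*Proof.* The derivative $A_{ab}$ is the sum of the values of $\sin\phi$ at the four corners $(\pm a,\pm b)$. By (2.1), $A$ is a signed sum of the values of $\phi$ at the same corners. The inequality $|\sin(\theta\pm\theta')|\le|\sin\theta|+|\sin\theta'|$ gives (3.1).

Where $A\le1$, put $Z=2\tan(A/2)$, so that $A\le Z\le2A$. Since $A_a,A_b\ge0$,
$$Z_{ab}=\frac{A_{ab}+\tan(A/2)\,A_aA_b}{\cos^2(A/2)}\ \ge\ \frac{\sin A}{\cos^2(A/2)}=Z.$$
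As $Z$ is nondecreasing in each variable, integration gives
$$Z(a,b)\ge Z(a_0,b_0)+\int_{a_0}^a\int_{b_0}^bZ.$$
Iterating this inequality produces the series for $I_0$, and (3.2) follows. ∎

### 3.2. The area of a unit cell

A *cell* is a translate of $[-1,1]^2$. For $\rho>2$, let $m(\rho)$ be the supremum of $\mu([-1,1]^2)$ over all regular solutions on the diamond $\|(u,v)\|<\rho$. The function $m$ is nonincreasing, and $m\le4$.

**Proposition 3.1.** *We have $m(\rho)\le C\sqrt\rho\,e^{-\rho}$.*

*Proof.* To use (3.2) we need $A\le1$, whereas so far we know only $A<2\pi$. We close this gap in three steps.

*Step 1: $m(\rho)\to0$.* Let $\delta=A(1,1)$ and $1\le b<\rho-1$. On $[0,1]$, the function $a\mapsto A(a,b)$ increases from $0$ to at least $\delta$, with slope at most $4b$. By (3.1),
$$A_b(1,b)\ge\int_0^1|\sin A(a,b)|\,da\ge\frac1{4b}\int_0^\delta|\sin\theta|\,d\theta.$$
Integrating in $b$ and using $A<2\pi$, we get
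$$\int_0^\delta|\sin\theta|\,d\theta\le\frac{8\pi}{\ln(\rho-1)}.$$

*Step 2: exponential decay.* Fix an integer $N$ with $I_0(2N-2)\ge4N^2$. The square $[-N,N]^2$ is tiled by $N^2$ cells whose centres have norm less than $2N$. Hence
$$A(N,N)\le N^2m(\rho-2N),$$
and by Step 1 this is at most $1$ for large $\rho$. Now (3.2) gives $m(\rho)\le\frac12m(\rho-2N)$ for large $\rho$. Therefore $m(\rho)\le Ce^{-c\rho}$.

*Step 3: the exact exponent.* Let $\rho_0>2$ be a constant to be chosen. For $\rho\ge\rho_0+4$, take the integer $N$ with $\rho-\rho_0-2<2N\le\rho-\rho_0$.

The cells tiling $[-N,N]^2$ have centres $(\pm(N-1-2i),\pm(N-1-2j))$, where $i,j\ge0$ and both brackets are nonnegative. Such a centre has norm $2N-2-2i-2j$. By Step 2,
$$A(N,N)\le4\sum_{i,j\ge0}Ce^{-c(\rho_0+2i+2j)}\le1$$
if $\rho_0$ is large enough. Then (3.2) yields
$$A(1,1)\le\frac2{I_0(2N-2)}\le C\sqrt\rho\,e^{-\rho}.$$
For $\rho<\rho_0+4$ the claim follows from $m\le4$. ∎

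### 3.3. Proof of Theorem 1.1

Let $\nu=du\,dv=dA/\sin\phi$, regarded as a measure on $B_R$. For $p\in B_3$ and $\zeta\in[-1,1]^2$, let $T_\zeta p$ be the value at $w(p)+\zeta$ of the lift through $p$. By Lemma 2.1,
$$\iint_{[-1,1]^2}\sin\phi(T_\zeta p)\,d\zeta\le m(R-3). \tag{3.3}$$

In the local coordinates $w$, the map $T_\zeta$ is a translation, so it preserves $\nu$ locally. Also $T_\zeta(B_3)\supset B_1$: for $q\in B_1$, the point $T_{-\zeta}q$ lies in $B_3$ and is mapped to $q$. Thus
$$\int_{B_3}\sin\phi(T_\zeta p)\,d\nu(p)\ge\int_{B_1}\sin\phi\,d\nu=\operatorname{Area}(B_1).$$
Integrating in $\zeta$ and using (3.3), we find
$$4\operatorname{Area}(B_1)\le m(R-3)\,\nu(B_3).$$

By (2.2), $\nu(B_3)\le\int_{B_3}\kappa\,dA$, so Proposition 3.1 gives the first assertion. The lower bound for $\mathcal W$ follows by the Cauchy–Schwarz inequality, and the upper bound is (2.4). ∎

## 4. Asymptotic analysis. Proof of Theorems 1.2 and 1.3

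Consider a sequence of immersions of $B_{R_n}$ with $R_n\to\infty$ and
$$\limsup_{n\to\infty}\frac{\sup\kappa}{\cosh R_n}\le1. \tag{4.1}$$
We omit the index $n$ and always assume that $n$ is large. Put
$$\epsilon=\inf_{B_R}\psi,\qquad \eta=e^{-\sqrt R/4}.$$
Since $\sup\kappa=\cot(\epsilon/2)$, condition (4.1) says that $\liminf\epsilon e^R\ge4$. In particular, $\epsilon\ge e^{-R}$. We shall prove that $\epsilon e^R\to4$.

### 4.1. Near the centre

#### Step 1: the angle does not switch between $0$ and $\pi$

This step uses the amplification in a thin layer along a characteristic.

**Lemma 4.1.** *Let $X$ be a lift over a cell $S$ whose centre is mapped to distance at most $1$ from $O$. Then*
$$\iint_S\phi\,du\,dv\le\eta\qquad\text{or}\qquad\iint_S(\pi-\phi)\,du\,dv\le\eta.$$

*Proof.* Translate the coordinates so that $S=[-1,1]^2$. The lift extends to the diamond of radius $R-1$. On $S'=[-3,3]^2$, Proposition 3.1 gives
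$$\mu(S')\le9\,m(R-5)\le C\sqrt R\,e^{-R}.$$
Put $\lambda=e^{-R+\sqrt R/2}$, and call a point *good* if $\psi<\lambda$ there. The remaining points of $S'$ form a set of Lebesgue measure
$$\beta\le\frac{\mu(S')}{\sin\lambda}\le C\sqrt R\,e^{-\sqrt R/2}.$$
Say that two points have the same *type* if both have $\phi\le\pi/2$ or both have $\phi>\pi/2$.

We claim that two good points of $S'$ on one coordinate line, at distance at least $1$, have the same type. Suppose instead that
$$\phi(u_1,v)<\lambda,\qquad\phi(u_2,v)>\pi-\lambda,\qquad|u_1-u_2|\ge1.$$
Let $\Pi=[u_1,u_2]\times[v,v+R-8]$ if $u_1<u_2$, and $\Pi=[u_2,u_1]\times[v-R+8,v]$ otherwise. This rectangle lies in the diamond. In both cases (2.1) and $0<\phi<\pi$ give
$$\mu(\Pi)<2\lambda.$$

Now apply (3.2) about the centre of $\Pi$, with
$$a=\tfrac12,\qquad b=\tfrac R2-4,\qquad a_0=\tfrac14,\qquad b_0=1.$$
Since $A(a_0,b_0)\ge\sin\epsilon\ge\frac12e^{-R}$, we obtain
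$$\mu(\Pi)\ge\tfrac14e^{-R}I_0\big(\sqrt{R/2-5}\,\big)>2\lambda.$$
This contradiction proves the claim for lines $v=\mathrm{const}$. The other family is symmetric.

Choose $(u,v)$ and $(u',v')$ uniformly in $S$, and $\tilde u,\tilde v$ uniformly in $[2,3]$, all independently. Consider the chain
$$(u,v),\quad(\tilde u,v),\quad(\tilde u,\tilde v),\quad(u',\tilde v),\quad(u',v').$$
Each of these five points has probability density at most $1$ on $S'$. Consecutive points lie on a coordinate line at distance at least $1$. By the claim, the two endpoints have different types with probability at most $5\beta$.

If the less frequent type occupies a fraction $\theta\le\frac12$ of $S$, then $\theta\le2\theta(1-\theta)\le5\beta$. One of the two integrals in the lemma is therefore at most
$$\tfrac\pi2\,\mu(S')+4\pi\theta\le\eta.\qquad∎$$

#### Step 2: continuation along the neck

We call the line $x=0$ the *neck*. Let $X$ be the lift with $X(0)=O$. Reversing one asymptotic field if necessary, we may assume that the first alternative of Lemma 4.1 holds on $[-1,1]^2$.

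Let $\Delta(u,v)$ be the triangle bounded by the neck and the two coordinate lines through $(u,v)$, and put
$$\Theta(u,v)=\mu(\Delta(u,v))\ge0.$$
This function is $C^1$, vanishes on the neck, and satisfies $\Theta_{uv}=\sin\phi$ on both sides of it. By (2.1),
$$\phi(u,v)=f(u)+g(v)+\Theta(u,v) \tag{4.2}$$
with continuous $f,g$. This holds on each domain used below, since each contains the triangles $\Delta$ of its points and meets every coordinate line in an interval.

**Lemma 4.2.** *The lift extends to*
$$\mathcal D=\{|u|<2R,\ |v|<2R,\ |x|<R-1\}.$$
*The functions $f,g$ can be chosen so that*
$$\int_{-2R}^{2R}(|f|+|g|)\le CR^2\eta. \tag{4.3}$$
*In $\mathcal D$ we have*
$$d(O,X[x,y])\le CR\eta+\Big|\int_0^x\cos\tfrac12\phi[x',y]\,dx'\Big|\le1+|x|. \tag{4.4}$$

*Proof.* Let $E_j=[j-1,j+1]$ and $S_j=E_j\times(-E_j)$. Suppose the neck has been lifted from $0$ to the centre of $S_j$, within distance $1$ of $O$. The lift then extends to $S_j$, and Lemma 4.1 applies.

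Consecutive cells overlap in a square of area $1$, so they satisfy the same alternative. By induction it is the first one. On $S_j$ we have $\Theta\le\mu(S_j)\le\eta/4$, and hence
$$\iint_{S_j}|f(u)+g(v)|\,du\,dv\le2\eta.$$
If $\gamma_j$ is the mean of $f$ on $E_j$, it follows that
$$\int_{-E_j}|g+\gamma_j|\le\eta,\qquad\int_{E_j}|f-\gamma_j|\le2\eta. \tag{4.5}$$

By (2.3), the lift of the neck across $S_j$ has length at most
$$\int_{E_j}\phi(u,-u)\,du\le3\eta.$$
The induction therefore continues in both directions up to $|j|\le2R+1$, and the lifted neck stays within distance $CR\eta$ of $O$. Lemma 2.1 gives the extension to $\mathcal D$, and (2.3) gives (4.4).

Finally, (4.5) on overlapping intervals implies $|\gamma_{j+1}-\gamma_j|\le4\eta$. Add a constant to $f$ and subtract it from $g$ so that $\gamma_0=0$. Summing (4.5) over $j$ gives (4.3). ∎

### 4.2. The linear stage

#### Step 3: an upper bound

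Let $\Delta$ be one of the triangles above, with its base in $\mathcal D$ and its apex at height $|x|\le R+1$. For $M\ge4$,
$$\mu\big(\Delta\cap\{|x|\le R-M\}\big)\le CM^2e^{-M}. \tag{4.6}$$
Indeed, the part of $\Delta$ where $M+k\le R-|x|\le M+k+1$ is covered by $C(M+k)$ cells centred in that part. By (4.4) and Lemma 2.1, each of these cells has $\mu$-measure at most $m(M+k-1)$. Proposition 3.1 and summation over $k\ge0$ give (4.6).

In particular, in $\mathcal D$,
$$0\le\Theta[\pm(R+t),y]\le Ct^2e^t,\qquad t\le-4. \tag{4.7}$$

#### Step 4: a lower bound

We have no control of $\phi_x$ on the neck, so we eliminate it by reflection. For $x\ge0$ put
$$\bar\phi[x,y]=\tfrac12\big(\phi[x,y]+\phi[-x,y]\big),\qquad q=\frac{\sin\phi[x,y]+\sin\phi[-x,y]}{2\bar\phi[x,y]}.$$
Since $0\le\theta-\sin\theta\le\theta^2/\pi$ on $[0,\pi]$,
$$0<q\le1,\qquad1-q\le\bar\phi.$$

Let $JF$ denote the integral of $F$ over $\Delta(u,v)$ with respect to $du\,dv$. Apply (2.1) to the rectangle with corners $[\pm x,y]$ and $[0,y\pm x]$. Using $\phi\ge\epsilon$ at the two corners on the neck, we get
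$$\bar\phi\ge\epsilon+J(q\bar\phi).$$
On the other hand, $\cosh x=1+J(\cosh x)$. Hence $h=\max(\epsilon\cosh x-\bar\phi,\,0)$ satisfies
$$h\le Jh+\epsilon\,J\big((1-q)\cosh x\big).$$

The operator $\sum_{j\ge1}J^j$ has the positive kernel
$$I_0\big(2\sqrt{(u-u')(v-v')}\,\big)\le e^{x-x'}.$$
Therefore $h\le\epsilon e^xJ(1-q)\le\epsilon e^xJ\bar\phi$. By (4.2), (4.3) and (4.7),
$$J\bar\phi\le CR^3\eta+Ct^2e^t\qquad\text{at }x=R+t,\quad t\le-4.$$
We conclude that
$$\bar\phi[R+t,y]\ge\epsilon e^R\,e^t\Big(\tfrac12-Ct^2e^t-CR^3\eta\Big),\qquad t\le-4. \tag{4.8}$$

### 4.3. Near the rim

#### Step 5: the limiting pulse

Consider the functions $\Theta[\pm(R+t),y]$ on the half-plane $t\le-4$. They are bounded by (4.7).

They are also equicontinuous on compact sets. For two points of such a set at distance $\delta$, the parts of their triangles with $|x|\ge R-M$ differ by a set of area at most $CM\delta$. The remaining parts are controlled by (4.6).

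Pass to a subsequence along which these functions converge locally uniformly to $\Phi_\pm(t,y)$, and along which
$$\epsilon e^R\to E\in[4,\infty].$$
By (4.2) and (4.3), $\phi[\pm(R+t),y]\to\Phi_\pm$ in $L^1_{\rm loc}$. Using (4.6) for the tails, we can pass to the limit in the definition of $\Theta$. This gives
$$\Phi_\pm=J_\infty\sin\Phi_\pm,\qquad0\le\Phi_\pm\le Ct^2e^t,$$
where
$$J_\infty F(t,y)=\frac12\iint_{t'<t-|y-y'|}F(t',y')\,dt'\,dy'.$$

The next lemma expresses the universality of the pulse. It is proved in Appendix A.

**Lemma 4.3.** *Let $\Phi$ be continuous on $\{t\le-4\}$, with $|\Phi|\le Ct^2e^t$ and $\Phi=J_\infty\sin\Phi$. Then $\Phi=4\arctan(\alpha e^t)$ for some real constant $\alpha$.*

Thus $\Phi_\pm=4\arctan(\alpha_\pm e^t)$ with $\alpha_\pm\ge0$. We use this formula to define $\Phi_\pm$ for all $t$. Passing to the limit in (4.8), we obtain
$$\tfrac12(\Phi_++\Phi_-)\ge E\,e^t\big(\tfrac12-Ct^2e^t\big)$$
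for all sufficiently negative $t$. Dividing by $e^t$ and letting $t\to-\infty$ gives
$$E\le4(\alpha_++\alpha_-). \tag{4.9}$$

#### Step 6: the position of the rim

In the nonlinear stage, the hyperbolic length of a line $y=\mathrm{const}$ grows more slowly than $x$. The coordinates can therefore be continued past $|x|=R$, and this determines the sharp constant.

We treat the sign $+$, the other being symmetric. Write $\alpha=\alpha_+$ and $\Phi=\Phi_+$, and put
$$\ell(t)=t-\ln(1+\alpha^2e^{2t})=-\ln\big(e^{-t}+\alpha^2e^t\big).$$

**Lemma 4.4.** *Let $t_0\in[-1,1]$ and $y_0\in\mathbb R$, and suppose that $\ell<0$ on $(-\infty,t_0]$. Then, for large $n$, the lift extends to*
$$G(t_0)=\{x\ge0,\ x+|y-y_0|<R+t_0\}.$$
*Moreover, $\phi[R+t,y]\to\Phi(t)$ in $L^1_{\rm loc}(\{t+|y-y_0|<t_0\})$.*

*Proof.* We have $G(-1)\subset\mathcal D$. Let $t_n\in[-1,t_0]$ be the largest number such that the lift extends to $G(t_n)$. On this set, (4.2) holds with the same $f,g$, and (4.4) remains valid.

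Take a point of $G(t_n)$ with $t=x-R\ge-4$, and subtract the integral formulas for $\Theta$ and $\Phi$. The part of the backward cone with $t'\le-4$ contributes $o(1)$, uniformly, by Step 5, (4.3) and (4.6). On the rest of the cone, which lies in a fixed bounded set,
$$|\sin\phi-\sin\Phi|\le|f|+|g|+|\Theta-\Phi|.$$
By (4.3) and Gronwall's inequality, $\Theta-\Phi\to0$ uniformly on $G(t_n)\cap\{t\ge-4\}$.

Fix $M>4$. By Step 5 and (4.3), $\phi-\Phi\to0$ in $L^1$, uniformly over the segments $y=\mathrm{const}$, $-M\le t'\le t$ that end in $G(t_n)\cap\{t\ge-4\}$. A direct calculation gives
$$1-\cos(\Phi/2)=\frac d{dt}\ln(1+\alpha^2e^{2t}).$$
At the points of $G(t_n)$ with $t\ge-4$, the estimate (4.4) therefore yields
$$d(O,X)\le R+t-\int_{-M}^t\big(1-\cos(\Phi/2)\big)\,dt'+o(1)=R+\ell(t)+\ln(1+\alpha^2e^{-2M})+o(1).$$
At the points with $t\le-4$, we have $d(O,X)\le R-3$.

Choosing $M$ large, we find $\delta>0$, independent of $n$, such that $d(O,X)\le R-\delta$ throughout $G(t_n)$. By Lemma 2.1, the lift extends to $G(t_n+\delta/2)$. The maximality of $t_n$ forces $t_n=t_0$. The convergence has been shown above. ∎

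Suppose that $\alpha>\frac12$. Then $\ell\le-\ln(2\alpha)<0$ everywhere, and Lemma 4.4 applies with $t_0=1$. But $\Phi(t)>\pi$ for $\ln2<t<1$, whereas $\phi<\pi$. This contradicts the convergence in the lemma. Hence
$$\alpha_+\le\tfrac12,\qquad\alpha_-\le\tfrac12. \tag{4.10}$$

### 4.4. Proof of Theorems 1.2 and 1.3

By (4.9) and (4.10),
$$4\le E\le4(\alpha_++\alpha_-)\le4.$$
Thus $E=4$ and $\alpha_+=\alpha_-=\frac12$.

Every subsequence has a further subsequence to which this argument applies. So every sequence satisfying (4.1) has $\epsilon e^R\to4$, that is, $\sup\kappa/\cosh R\to1$. It follows that
$$\liminf_{R\to\infty}\frac{\mathcal K(R)}{\cosh R}\ge1.$$
Together with the bound $\mathcal K(R)\le\cosh R$ of Section 2, this proves Theorem 1.2.

For $\alpha=\frac12$ we have $\ell(t)<0$ whenever $t<\ln2$. Every compact subset of $\{t<\ln2\}$ is covered by finitely many cones $\{t+|y-y_0|<t_0\}$ with $-1\le t_0<\ln2$. Lemma 4.4 gives the convergence in Theorem 1.3 along the chosen subsequence. The limit does not depend on the subsequence, so the whole sequence converges. ∎

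## Appendix A. Proof of Lemma 4.3

Let $\mathcal X$ be the Banach space of continuous functions on $\{t\le-4\}$ with finite norm $\sup e^{-2t}|F|$. Since $J_\infty e^{2t}=\frac14e^{2t}$, the operator $J_\infty$ has norm at most $\frac14$ on $\mathcal X$.

*Step 1: reduction to the linear equation.* We have $\sin\Phi-\Phi=O(t^6e^{3t})$, so this function belongs to $\mathcal X$. Define
$$H=(1-J_\infty)^{-1}J_\infty(\sin\Phi-\Phi)\in\mathcal X,\qquad L=\Phi-H.$$
Then $L=J_\infty L$ and $|L|\le Ct^2e^t$. In particular, $L_{tt}-L_{yy}=L$ in the sense of distributions.

*Step 2: $L$ does not depend on $y$.* Let $\chi$ be a Schwartz function with $\hat\chi\in C_c^\infty(\mathbb R\setminus\{0\})$, and let $L_\chi=L*\chi$, the convolution being taken in $y$. Since
$$\partial_t^2L_\chi=L*(\chi+\chi''),$$
the functions $L_\chi$ and $\partial_t^2L_\chi$ are $O(t^2e^t)$ uniformly in $y$. By interpolation, so is $\partial_tL_\chi$.

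The linear Cauchy problem from time $t-\tau$ to time $t$ is solved by the Fourier multipliers
$$\cosh\big(\tau\sqrt{1-\xi^2}\big),\qquad\frac{\sinh\big(\tau\sqrt{1-\xi^2}\big)}{\sqrt{1-\xi^2}},$$
which are entire in $\xi$. Multiply them by a cutoff in $C_c^\infty(\mathbb R\setminus\{0\})$ equal to $1$ near the support of $\hat\chi$.

Near the support of the cutoff, $|\operatorname{Re}\sqrt{1-\xi^2}|$ is bounded by a constant less than $1$. The products and their first two $\xi$-derivatives are therefore $O(e^{\sigma\tau})$ for some $\sigma<1$. The corresponding convolution kernels have $L^1$ norms $O(e^{\sigma\tau})$. Hence
$$|L_\chi(t,y)|\le C_\chi\,e^{\sigma\tau}(t-\tau)^2e^{t-\tau}\longrightarrow0\qquad\text{as }\tau\to\infty.$$

Thus the Fourier transform of $L(t,\cdot)$ is supported at the origin. So $L(t,\cdot)$ is a bounded polynomial, that is, a constant. The equation $L_{tt}=L$ and the decay as $t\to-\infty$ now give $L=4\alpha e^t$ for some $\alpha\in\mathbb R$.

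*Step 3: return to the nonlinear equation.* The function $\Phi_\alpha=4\arctan(\alpha e^t)$ satisfies $\Phi_\alpha=J_\infty\sin\Phi_\alpha$, and $\Phi_\alpha-4\alpha e^t\in\mathcal X$. Therefore $\Phi-\Phi_\alpha\in\mathcal X$, and
$$|\Phi-\Phi_\alpha|\le J_\infty|\Phi-\Phi_\alpha|.$$
Since $J_\infty$ has norm at most $\frac14$, we conclude that $\Phi=\Phi_\alpha$. ∎
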